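\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,dsfont,enumitem}
\usepackage[breaklinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\F}{\mathcal F}
\newcommand{\Fh}{\mathcal F_h^{\mathrm{ani}}}
\newcommand{\one}{\mathds 1}
\newcommand{\bM}{\mathbf M}
\newcommand{\bN}{\mathbf N}
\newcommand{\bX}{\mathbf X}
\newcommand{\bY}{\mathbf Y}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Sharp anisotropic FUP]{Sharp anisotropic FUP in all dimensions and quantum open baker's maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

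\begin{abstract}
We prove a \emph{continuous fractal uncertainty principle (FUP)} in $\R^d$ for every $d$ and every diagonal dilation group. The only hypothesis is that the two sets do not approximately contain a subspace and its orthogonal complement, and this is necessary for an estimate that is uniform across scales. The theorem settles a question of Jin--Zhang--Zhang on Bedford--McMullen carpets. It is also new for isotropic sets, where it removes line porosity from Cohen's theorem. We deduce a discrete FUP and a \emph{spectral gap} for anisotropic quantum open baker's maps whose size need not be a power of the base.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An open quantum system with a hyperbolic trapped set is expected to have a spectral gap. A main tool for proving this is the fractal uncertainty principle of Dyatlov--Zahl \cite{DZ}, which forbids a function to concentrate near fractal sets in both position and frequency. On the line it holds for all porous sets \cite{BD}. Two difficulties appear in higher dimensions. First, the Fourier transform of Lebesgue measure on a subspace $V$ is carried by $V^\perp$, so some porous sets have no FUP. Second, the dynamics usually expands different directions at different rates.

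Jin--Zhang--Zhang \cite{JZZ} overcame both difficulties for self-affine Cantor sets in a planar discrete model, and Li--Zhang \cite{LZ} extended this to all dimensions. The corresponding continuous estimate is left open in \cite[Section 4.1]{JZZ}. Even for isotropic sets, a continuous FUP under symmetric hypotheses is listed as open in \cite[Section 1.1]{LZ}. We solve both problems, without assuming any self-similarity.

\vskip2mm
\noindent\textbf{Notation.} Products and quotients of vectors are taken coordinatewise. For $\bN\in\mathbb N^d$, let $\Z_\bN=\prod_i\{0,\dots,N_i-1\}$, viewed as a group, and $\det\bN=\prod_iN_i$. We write $B(t)$ for the closed ball of radius $t$ about $0$, and $\D$ for the closed unit disc in $\mathbb C$. We set $\F f(\xi)=\hat f(\xi)=\int e^{-2\pi ix\cdot\xi}f(x)\,dx$ and $b(D)=\F^{-1}b\F$. Unmarked norms are $L^2$ or $\ell^2$ norms, or the associated operator norms.

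Given exponents $\boldsymbol\alpha\in(0,1]^d$, put $\alpha_*=\min_i\alpha_i$ and
\[
\Lambda_r=\operatorname{diag}(r^{\alpha_1},\dots,r^{\alpha_d}),\qquad X_h=X+\Lambda_h[-1,1]^d .
\]
A \emph{block} is the span of the coordinate vectors sharing one exponent. A subspace $V$ is \emph{invariant} if $\Lambda_rV=V$ for all $r>0$, that is, if $V$ is a sum of subspaces of the blocks. Then $V^\perp$ is invariant too. We always allow $V=0$ and $V=\R^d$.

\subsection{Anisotropic quantum baker's map}
Fix a \emph{base} $\bM=(M_1,\dots,M_d)$ of integers $M_i\ge2$. Put $M=\max_iM_i$ and $\alpha_i=\log M_i/\log M$, so that multiplication by $\bM$ is $\Lambda_M$. A nonempty \emph{alphabet} $\mathcal A\subset\Z_\bM$ defines the periodic \emph{Bedford--McMullen sponge}
\[
\bX=\Z^d+\Big\{\sum_{t\ge1}\mathbf a_t/\bM^t:\ \mathbf a_t\in\mathcal A\Big\}.
\]
It is closed, and $\bM\bX\subset\bX$. Let $\bY$ be the sponge of a second alphabet $\mathcal B$. We say that $(\mathcal A,\mathcal B)$ has an \emph{orthogonal pair} if, for some invariant $V$, the set $\bX$ contains a translate of $V$ and $\bY$ contains a translate of $V^\perp$. For $d=2$ and $M_1>M_2$, this means that one alphabet has a full row and the other a full column (Appendix~\ref{app:slices}).

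We say that $\bN$ has \emph{order} $k$ if $M_i^k\le N_i<M_i^{k+1}$ for all $i$, and $N_i=N_j$ whenever $M_i=M_j$. Let $\F_\bN$ be the unitary matrix with entries $(\det\bN)^{-1/2}e^{-2\pi i\,\mathbf j\cdot\mathbf l/\bN}$. Fix $\chi\in C_c^\infty((0,1)^d;[0,1])$ and put $\chi_\bN(\mathbf j)=\chi(\mathbf j/\bN)$. When each $M_i$ divides $N_i$, the quantum open baker's map is the contraction
\[
B_\bN=\F_\bN^*\sum_{\mathbf a\in\mathcal A}\Pi_{\mathbf a}^*\,\chi_{\bN/\bM}\,\F_{\bN/\bM}\,\chi_{\bN/\bM}\,\Pi_{\mathbf a},
\qquad \Pi_{\mathbf a}u(\mathbf j)=u(\mathbf j+\mathbf a\bN/\bM),
\]
where $\Pi_{\mathbf a}:\ell^2(\Z_\bN)\to\ell^2(\Z_{\bN/\bM})$. Let $\varrho_k$ be the largest spectral radius of $B_\bN$ among all such $\bN$ of order $k$.

\begin{theorem}[Spectral gap]\label{thm:gap}\leavevmode
\begin{enumerate}[label=\emph{(\alph*)}]
\item For every alphabet, $\limsup_{k\to\infty}\varrho_k\le M^{-\beta}$, where $\beta>0$ depends only on $\bM$ and $\chi$.
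\item If $(\mathcal A,\mathcal A)$ has no orthogonal pair, the same bound holds with $\beta>0$ depending only on $\bM$ and $\mathcal A$.
\end{enumerate}
\end{theorem}

Theorem 1.1 of \cite{JZZ} is part (b) for $d=2$, $M_1>M_2$ and $\bN=\bM^k$. Part (a) needs no hypothesis because the cutoff itself opens the system.

\subsection{Anisotropic FUP}
Define the anisotropic semiclassical Fourier transform and the discretized sponge by
\[
\Fh f(\xi)=(\det\Lambda_h)^{-1/2}\hat f(\Lambda_h^{-1}\xi),\qquad
\mathcal X_\bN=\{\mathbf j\in\Z_\bN:\mathbf j\in\bN\bX+[-1,1]^d\},
\]
and define $\mathcal Y_\bN$ likewise. For $\bN=\bM^k$, the set $\mathcal X_\bN$ contains the usual $k$-th Cantor iterate.

\begin{theorem}[FUP for sponges]\label{thm:sponge}
The following are equivalent.
\begin{enumerate}[label=\emph{(\roman*)}]
\item $(\mathcal A,\mathcal B)$ has no orthogonal pair.
\item For some $C,\beta>0$, $\|\one_{\bY_h}\Fh\one_{\bX_h}\|\le Ch^\beta$ for all $h\in(0,1]$.
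\item For some $C,\beta>0$, $\|\one_{\mathcal Y_\bN}\F_\bN\one_{\mathcal X_\bN}\|\le CM^{-\beta k}$ for all $k\ge1$ and all $\bN$ of order $k$.
\end{enumerate}
\end{theorem}

For $d=2$, (ii) is the estimate asked for in \cite{JZZ}. Both theorems above follow from a result about arbitrary sets and arbitrary exponents $\boldsymbol\alpha$.

\begin{definition}
Let $0<\nu<1$. A set $X\subset\R^d$ is \emph{$\nu$-porous along $V$ at scale $r$} if for every $x\in\R^d$ there is $v\in V$ with $|v|\le1/\nu$ and
\[
\dist(x+v,\Lambda_r^{-1}X)\ge\nu .
\]
\end{definition}

Only the empty set is porous along $V=0$. Porosity along $\R^d$ is ball porosity.

\begin{theorem}[CFUP]\label{thm:main}
Let $X,Y\subset\R^d$ be closed and $h\in(0,1]$. For $r\in[h,1]$ consider the condition
\begin{equation}\label{eq:NO}
\begin{gathered}
\text{for every invariant $V$, either $X$ is $\nu$-porous along $V$ at scale $r$,}\\
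\text{or $Y$ is $\nu$-porous along $V^\perp$ at scale $h/r$.}
\end{gathered}
\end{equation}
\begin{enumerate}[label=\emph{(\alph*)}]
\item If \eqref{eq:NO} holds for all $r\in[h,1]$, then
\[
\|\one_{Y_h}\Fh\one_{X_h}\|\le Ch^\beta,
\]
where $C,\beta>0$ depend only on $d,\boldsymbol\alpha,\nu$.
\item If \eqref{eq:NO} fails for some $r$, then
\[
\|\one_{Y+\Lambda_{h/r}B(2\nu)}\,\Fh\,\one_{X+\Lambda_rB(2\nu)}\|\ge c_d>0,
\]
where $c_d$ depends only on $d$.
\end{enumerate}
\end{theorem}

\begin{remark}
Under the hypothesis of (a), apply (a) to $\Lambda_{\varepsilon/r}X$ and $\Lambda_{\varepsilon r/h}Y$ with parameter $\varepsilon^2$, where $\max(r,h/r)\le\varepsilon\le1$. This bounds the norm in (b), with $B(2\nu)$ replaced by $\Lambda_\varepsilon B(1)$, by $C\varepsilon^{2\beta}$. Thus, up to the value of $\nu$, condition \eqref{eq:NO} is what an FUP uniform across scales requires.
\end{remark}

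\begin{remark}
The proof uses compactness and gives no explicit $\beta$. We also do not decide whether a gap independent of $\chi$ can persist in Theorem~\ref{thm:gap} when there is an orthogonal pair.
\end{remark}

\subsection{Background and related works}
For isotropic sets, Bourgain--Dyatlov \cite{BD} proved Theorem~\ref{thm:main}(a) when $d=1$. Han--Schlag \cite{HS} treated the case where one set is a product. Cohen \cite{Coh2} proved it when one set is porous on balls and the other on all lines. These hypotheses imply \eqref{eq:NO}, which also allows both sets to contain lines or planes. Backus--Leng--Tao \cite{BLT} improved the volume bound for regular sets of small dimension under a different nonorthogonality condition. The continuous anisotropic results of \cite{JZZ} are planar, and they concern either the isotropic transform or a reflected carpet.

For $\bN=\bM^k$, the discrete FUP and the resulting gap are due to Dyatlov--Jin \cite{DJ1} for $d=1$, to Cohen \cite{Coh1} and Jin--Zhang--Zhang \cite{JZZ} for $d=2$, and to Li--Zhang \cite{LZ} for all $d$. For $d\ge2$ these proofs count torsion points on algebraic varieties. General $N$ was treated for $d=1$ in \cite{DJ2}.

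Several ideas below come from earlier work. Iterating a one-scale estimate is the strategy of \cite{BD}, and Jaye--Mitkovski \cite{JM} used compactness to prove estimates of that kind. Using a polynomial multiplier to move the support onto a line is Cohen's idea \cite{Coh1}. Passing to an invariant hyperplane and inducting on the dimension is the scheme of \cite{LZ}. The choice of radius in Lemma~\ref{lem:phase} resembles that of a P\'olya peak. The main new step is Proposition~\ref{prop:hyper}, which reaches a hyperplane in the continuous setting, where no nonzero polynomial need vanish on the support. We use neither number theory nor a Beurling--Malliavin theorem.

\subsection{Structure of the paper}
Section~\ref{sec:gap} deduces Theorem~\ref{thm:gap} from Theorem~\ref{thm:sponge}, and Section~\ref{sec:disc} deduces the latter from Theorem~\ref{thm:main}. Section~\ref{sec:cont} reduces Theorem~\ref{thm:main} to a uniqueness theorem for tempered distributions, which is proved in Section~\ref{sec:uniq}.

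The idea of that proof is as follows. Multiplication by a polynomial enlarges neither the support nor the Fourier support. A porous support is sparse, so a polynomial of low degree has a zero near each of its points in a large ball. After a translation, the phase of this polynomial varies rapidly near many of those points. We localize to one level set of the phase and zoom in until the level set looks flat.

\section{Reduction principle for spectral gap}\label{sec:gap}

We follow the approach of \cite{DJ1,JZZ}. Choose $c_\chi>0$ with $\supp\chi\subset[2c_\chi,1-2c_\chi]^d$. Fix $\tau\in(0,1)$, let $\bN$ have order $k$, and put $n=\lfloor(1-\tau)k\rfloor$. Let $S$ be the set of $\mathbf l\in\Z_\bN$ such that
\begin{equation}\label{eq:S}
\bM^t\mathbf l/\bN\in\Z^d+\big(\mathcal A+[c_\chi,1-c_\chi]^d\big)/\bM\qquad\text{for }0\le t<n .
\end{equation}
An error is \emph{negligible} if its norm is $O(M^{-mk})$ for every $m$.

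\subsection{Propagation of singularities}
\begin{proposition}[Long-time propagation]\label{prop:prop}
Up to a negligible error, $\|B_\bN^{2n}\|\le\|\one_S\F_\bN\one_S\|$.
\end{proposition}

\begin{proof}
Write $B=B_\bN$. For $\mathbf l=\mathbf l'+\mathbf a\bN/\bM$ with $\mathbf a\in\mathcal A$ and $\mathbf l'\in\Z_{\bN/\bM}$, Poisson summation gives
\[
|B(\mathbf j,\mathbf l)|=(\det\bM)^{-1/2}\chi(\bM\mathbf l'/\bN)\,\Big|\sum_{\mathbf p\in\Z^d}\hat\chi\Big(\frac{\bN\mathbf p-\mathbf j+\bM\mathbf l}{\bM}\Big)\Big| .
\]
The other columns vanish. Let $\widetilde B$ be obtained by deleting the entries with $\dist(\mathbf j-\bM\mathbf l,\bN\Z^d)>2^{\tau k/2}$. Then $B-\widetilde B$ is negligible, and so is $B^n-\widetilde B^n$.

If column $\mathbf l_0$ of $\widetilde B^n$ is nonzero, there are $\mathbf l_1,\dots,\mathbf l_n$ with $\widetilde B(\mathbf l_{t+1},\mathbf l_t)\ne0$. For $t<n$ we then have $\mathbf l_t/\bN\in(\mathcal A+\supp\chi)/\bM$. Modulo $1$, the $i$-th coordinate of $(\bM^t\mathbf l_0-\mathbf l_t)/\bN$ has size at most $2^{\tau k/2}M_i^{t-k}\le2^{-\tau k/2}$. Hence $\mathbf l_0\in S$ for large $k$, and $B^n-B^n\one_S$ is negligible.

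The matrices $\F_\bN$ and $\F_\bN B$ are symmetric, so $\F_\bN B\F_\bN^*$ is the transpose of $B$. Transposing the last estimate shows that $B^n-\F_\bN^*\one_S\F_\bN B^n$ is negligible. Thus $B^{2n}=B^n\one_S\F_\bN^*\one_S\F_\bN B^n$ up to a negligible error.
\end{proof}

\subsection{Reduction to FUP}
\begin{proof}[Proof of Theorem~\ref{thm:gap}]
For (b), let $\beta\le1$ be an exponent from Theorem~\ref{thm:sponge}(iii), and take $\tau=\beta/(4d)$. For $\mathbf l\in S$, the first $n$ digits of $\mathbf l/\bN$ lie in $\mathcal A$. So $S$ is covered by $O(M^{d\tau k})$ translates of $\mathcal X_\bN$. Translating either set does not change the norm in (iii). Therefore
\[
\|B_\bN^{2n}\|\le CM^{(2d\tau-\beta)k}=CM^{-\beta k/2},
\]
and taking $2n$-th roots gives $\limsup\varrho_k\le M^{-\beta/4}$.

For (a), choose $T$ with $2^{-T}\le c_\chi/M$. By \eqref{eq:S}, no coordinate of $\mathbf l/\bN$ has $T$ consecutive zeros among its first $n$ digits. Consider the sponge with base $\bM^T$ and alphabet $\prod_i\{1,\dots,M_i^T-1\}$. It is a product of null subsets of $\R$, so it contains no line and has no orthogonal pair with itself. The vector $\bN$ has order $\lfloor k/T\rfloor$ in this base, and $S$ is covered by $O(M^{d\tau k})$ translates of the discretization of this sponge. Now argue as in (b).
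\end{proof}

\section{Anisotropic discrete FUP}\label{sec:disc}

\subsection{Continuous FUP implies discrete FUP}
Comparisons of the following type appear in \cite{DJ2,Coh1,JZZ}.

\begin{lemma}[Implication]\label{lem:transfer}
For all $S,T\subset\Z_\bN$,
\[
\|\one_T\F_\bN\one_S\|\le C_d\,\|\one_{(T+[0,1]^d)/\bN}\,\F\,\one_{S+[0,1/2]^d}\| .
\]
\end{lemma}

\begin{proof}
Call the norm on the right $\mathfrak n$. For $u$ supported in $S$, put
\[
F_u(t)=(\det\bN)^{-1/2}\sum_{\mathbf j}u(\mathbf j)e^{-2\pi i\,\mathbf j\cdot t/\bN},\qquad f_u=\sum_{\mathbf j}u(\mathbf j)\one_{\mathbf j+[0,1/2]^d}.
\]
The Fourier transform of $\one_{[0,1/2]^d}$ has modulus at least $\pi^{-d}$ on $[0,1]^d$. Hence
\[
\int_{T+[0,1]^d}|F_u|^2\le C\int_{(T+[0,1]^d)/\bN}|\hat f_u|^2\le C\mathfrak n^2\|u\|^2 .
\]
The same bound holds for $\partial^\kappa F_u$ with $|\kappa|\le d$, since differentiation multiplies $u$ by $(-2\pi i\,\mathbf j/\bN)^\kappa$. Apply the Sobolev inequality on each cube $\mathbf l+[0,1]^d$ and sum over $\mathbf l\in T$.
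\end{proof}

\subsection{Porosity of sponges}
Let $\Theta$ be the compact set of diagonal matrices that are scalar on each block and have $i$-th entry in $[1,M_i]$. They preserve every invariant subspace.

\begin{lemma}\label{lem:spongeporous}
If $(\mathcal A,\mathcal B)$ has no orthogonal pair, there is $\nu>0$ such that $(\theta\bX,\bY)$ satisfies \eqref{eq:NO} for all $\theta\in\Theta$ and $0<h\le r\le1$.
\end{lemma}

\begin{proof}
Since $\bM\bX\subset\bX$, for each $r\le1$ we have $\Lambda_r^{-1}\bX\subset\Lambda_s\bX$ with some $s\in[1,M]$. The same holds for $\bY$. If the lemma fails for every $\nu=1/k$, there are invariant subspaces $V_k$, matrices $\theta_k\in\Theta$, numbers $s_k,s_k'\in[1,M]$ and points $x_k,\xi_k$ with
\begin{align*}
x_k+V_k\cap B(k)&\subset\theta_k\Lambda_{s_k}\bX+B(1/k),\\
\xi_k+V_k^\perp\cap B(k)&\subset\Lambda_{s_k'}\bY+B(1/k).
\end{align*}
By periodicity we may take $x_k,\xi_k$ bounded. A subsequential limit gives $x+V\subset\theta\Lambda_s\bX$ and $\xi+V^\perp\subset\Lambda_{s'}\bY$ with $V$ invariant. This is an orthogonal pair.
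\end{proof}

\subsection{Proof of Theorem \ref{thm:sponge}}
Assume (i). Lemma~\ref{lem:spongeporous} and Theorem~\ref{thm:main}(a) give (ii), uniformly with $\theta\bX$ in place of $\bX$. If $\bN$ has order $k$, write $\bN=\theta\bM^k$ with $\theta\in\Theta$, and put $h=M^{-k}$. Lemma~\ref{lem:transfer} gives
\begin{equation}\label{eq:CD}
\|\one_{\mathcal Y_\bN}\F_\bN\one_{\mathcal X_\bN}\|\le C\,\|\one_{\bY+\Lambda_h[-2,2]^d}\,\Fh\,\one_{\theta\bX+\Lambda_h[-2,2]^d}\| .
\end{equation}
The sets on the right are covered by $2^d$ translates of $\bY_h$ and $(\theta\bX)_h$ respectively. This proves (iii).

For the converse we use a simple lower bound. Suppose an operator has kernel $\kappa e^{-2\pi i\langle x,\xi\rangle}$, where $\kappa>0$ and the pairing is bilinear. If $|\langle x-x_0,\xi-\xi_0\rangle|\le1/5$ on $P\times P'$, then testing on $e^{2\pi i\langle x,\xi_0\rangle}\one_P$ shows that its norm from $L^2(P)$ to $L^2(P')$ is at least
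\begin{equation}\label{eq:LB}
\tfrac14\kappa\,(|P||P'|)^{1/2}.
\end{equation}

Suppose $x_0+V\subset\bX$ and $\xi_0+V^\perp\subset\bY$, and take $\bN=\bM^k$. Let $P$ and $P'$ be the sets of integer points in
\[
\bN\big(x_0+V\cap B(c)\big)+[-\tfrac12,\tfrac12]^d\quad\text{and}\quad\bN\big(\xi_0+V^\perp\cap B(c)\big)+[-\tfrac12,\tfrac12]^d .
\]
For small fixed $c$ and large $k$, they inject into $\mathcal X_\bN$ and $\mathcal Y_\bN$. Since $\bN V=V$, we have $|(\mathbf j-\bN x_0)\cdot(\mathbf l-\bN\xi_0)/\bN|\le1/5$ on $P\times P'$. A unit cube meets an affine subspace in bounded volume, so $\#P\cdot\#P'\ge c'\det\bN$. By \eqref{eq:LB}, the left side of \eqref{eq:CD} does not tend to $0$. Hence (iii) fails, and by \eqref{eq:CD} so does (ii). \qed

\section{Anisotropic continuous FUP}\label{sec:cont}

Fix $\boldsymbol\alpha$ and $\nu$. Call a pair $(X,Y)$ \emph{admissible at scale $r>0$} if it satisfies \eqref{eq:NO} with $h=1$. Admissibility passes to subsets and translates. The pair $(\Lambda_\rho^{-1}X,\Lambda_\rho Y)$ is admissible at scale $r$ exactly when $(X,Y)$ is admissible at scale $\rho r$. Call a tempered distribution $f$ \emph{porous} if $(\supp f,\supp\hat f)$ is admissible at every scale.

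\begin{theorem}[Uniqueness]\label{thm:uniq}
The only porous tempered distribution is $0$.
\end{theorem}

This is proved in Section~\ref{sec:uniq}. That proof uses the next lemma, and nothing else from this section.

\subsection{Compactness lemma}
\begin{lemma}\label{lem:compact}
Let $(X_k,Y_k)$ be pairs of closed sets, admissible at all scales in $[1/k,k]$, and let $\eta_k\to0$. Suppose that unit vectors $g_k\in L^2(\R^d)$ and measurable sets $Z_k\subset X_k+B(\eta_k)$ satisfy
\[
\|\one_{Z_k^c}\,g_k\|+\|\one_{(Y_k+B(\eta_k))^c}\,\hat g_k\|\to0 .
\]
Then there are a nonzero porous distribution $f$ and points $x_k$ such that, along a subsequence, $\dist(x,Z_k-x_k)\to0$ for every $x\in\supp f$.
\end{lemma}

\begin{proof}
For $z=(x,\xi)$ let $\pi(z)g(y)=e^{2\pi i\xi\cdot y}g(y-x)$. Let $\varphi_0$ be an $L^2$-normalized Gaussian, and put $\mathcal Gg(z)=\langle g,\pi(z)\varphi_0\rangle$. The map $\mathcal G$ is an isometry into $L^2(\R^{2d})$ and is continuous between the Schwartz spaces \cite{Gr}. Define
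\[
\|g\|_*^2=\int(1+|z|)^{-2d-1}|\mathcal Gg(z)|^2\,dz .
\]
The identity $\langle g,\varphi\rangle=\langle\mathcal Gg,\mathcal G\varphi\rangle$ bounds $|\langle g,\varphi\rangle|$ by $\|g\|_*$ times a Schwartz seminorm of $\varphi$. By Fubini's theorem, $\int\|\pi(z)^{-1}g\|_*^2\,dz=C_0\|g\|^2$.

Put $e_k=\one_{Z_k^c}g_k$ and $e_k'=\one_{(Y_k+B(\eta_k))^c}(D)g_k$. Choose positive $\varepsilon_k\to0$ bounding their norms. Since $\int|\mathcal Gg_k|^2=1$, some $z_k=(x_k,\xi_k)$ satisfies
\[
\|\pi(z_k)^{-1}g_k\|_*^2+\varepsilon_k^{-2}\big(\|\pi(z_k)^{-1}e_k\|_*^2+\|\pi(z_k)^{-1}e_k'\|_*^2\big)<4C_0|\mathcal Gg_k(z_k)|^2 .
\]
Let $f_k=\pi(z_k)^{-1}g_k/\mathcal Gg_k(z_k)$. A subsequence converges in $\mathcal S'$ to some $f$, and $\langle f,\varphi_0\rangle=1$. The parts of $f_k$ coming from $e_k$ and $e_k'$ tend to $0$ in $\mathcal S'$. So $f$ is a limit of functions vanishing off $Z_k-x_k$, and $\hat f$ is a limit of functions vanishing off $Y_k+B(\eta_k)-\xi_k$. Hence each point of $\supp f$ is a limit of points of $Z_k-x_k$, and therefore of $X_k-x_k$. Likewise each point of $\supp\hat f$ is a limit of points of $Y_k-\xi_k$.

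Fix $r$ and $V$. One alternative in \eqref{eq:NO} holds for infinitely many $k$, say the first. Given $x$, choose $v_k\in V\cap B(1/\nu)$ with $\dist(x+v_k,\Lambda_r^{-1}(X_k-x_k))\ge\nu$. Any limit point $v$ satisfies $\dist(x+v,\Lambda_r^{-1}\supp f)\ge\nu$. The second alternative is treated in the same way. Thus $f$ is porous.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
\emph{Step 1. One scale.} There is $\eta>0$, depending only on $d,\boldsymbol\alpha,\nu$, such that
\begin{equation}\label{eq:onescale}
\|\one_{X+B(\eta)}\,\one_{Y+B(\eta)}(D)\|\le1-\eta
\end{equation}
for all closed pairs $(X,Y)$ admissible at all scales in $[\eta,1/\eta]$. Otherwise, counterexamples with $\eta=1/k$ would supply functions as in Lemma~\ref{lem:compact}, contradicting Theorem~\ref{thm:uniq}.

\emph{Step 2. Cutoffs.} Assume the hypothesis of (a), and put $Y^*=\Lambda_h^{-1}Y$. Then $(X,Y^*)$ is admissible at all scales in $[h,1]$, and the norm to be estimated is
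\[
\mathfrak n=\|\one_{X_h}\,\one_{Y^*+[-1,1]^d}(D)\| .
\]
Let $L\ge1/\eta$ be a large constant and $r_j=L^{-j}$. Let $J$ be the largest integer with $r_{J+1}\ge h$; we may assume $J\ge1$. For $1\le j\le J$ put $X^j=\Lambda_{r_j}^{-1}X$ and $Y^j=\Lambda_{r_j}Y^*$. This pair is admissible at all scales in $[1/L,L]$.

Choose smooth $a_j,b_j:\R^d\to[0,1]$ that equal $1$ on $X^j+B(\eta/2)$ and $Y^j+B(\eta/2)$ respectively, are supported in the corresponding $\eta$-neighborhoods, and have derivatives bounded in terms of $\eta$ alone. Set
\[
S_j=a_j(\Lambda_{r_j}^{-1}x),\qquad T_j=b_j(\Lambda_{r_j}D),\qquad W_j=S_j\cdots S_1\,T_j\cdots T_1,
\]
and $W_0=I$. If $\sqrt d\,L^{-\alpha_*}\le\eta/2$, these multipliers equal $1$ on $X_h$ and $Y^*+[-1,1]^d$ respectively. Hence $\mathfrak n\le\|W_J\|$. By \eqref{eq:onescale}, $\|S_jT_j\|\le1-\eta$.

Put $\kappa=L^{-\alpha_*}$. For $i<j$, a linear change of variables turns $S_i$ and $T_j$ into $a(x)$ and $b_j(\hbar D)$, where $\hbar=\kappa^{j-i}$ and $a(x)=a_i(\hbar^{-1}\Lambda_{r_j/r_i}x)$. The derivatives of $a$ are uniformly bounded. The standard estimate $\|[a(x),b(\hbar D)]\|\le C\hbar$, in which $C$ depends only on finitely many sup norms of derivatives of $a$ and $b$ \cite[Chapter 4]{Zw}, gives
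\[
\|[S_i,T_j]\|\le C_1\kappa^{j-i},
\]
with $C_1$ independent of $L$.

\emph{Step 3. Iteration.} Commuting $T_j$ past $S_{j-1}\cdots S_1$ gives
\[
W_j=S_jT_jW_{j-1}+\sum_{i=1}^{j-1}S_j\cdots S_{i+1}\,[S_i,T_j]\,W_{i-1}\,T_{j-1}\cdots T_i .
\]
Consequently
\[
\|W_j\|\le(1-\eta)\|W_{j-1}\|+C_1\sum_{i=1}^{j-1}\kappa^{j-i}\|W_{i-1}\| .
\]
Let $q=1-\eta/2$, and take $L$ so large that $C_1\sum_{l\ge1}(\kappa/q)^l\le\eta/2$. Induction gives $\|W_j\|\le q^j$. This proves (a) with $\beta=\log(1/q)/\log L$.

\emph{Step 4. Sharpness.} Suppose \eqref{eq:NO} fails for $r$ and $V$, as witnessed by points $x_0$ and $\xi_0$. Then
\begin{align*}
P&=\Lambda_r\big(x_0+V\cap B(1/\nu)+V^\perp\cap B(\nu/10)\big)\subset X+\Lambda_rB(2\nu),\\
P'&=\Lambda_{h/r}\big(\xi_0+V^\perp\cap B(1/\nu)+V\cap B(\nu/10)\big)\subset Y+\Lambda_{h/r}B(2\nu).
\end{align*}
On $P\times P'$ the phase, centered at $(\Lambda_rx_0,\Lambda_{h/r}\xi_0)$, is at most $1/5$. Also $|P||P'|\ge c\det\Lambda_h$ with $c$ depending only on $d$. Now \eqref{eq:LB} proves (b). \qed

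\section{Uniqueness for porous distributions}\label{sec:uniq}

\subsection{The phase of a polynomial}
Fix $\epsilon\in(0,1/4]$. Constants in this subsection depend only on $d$ and $\epsilon$. Let $\mathcal U$ be the class of plurisubharmonic functions $p$ on $\mathbb C^d$ with
\[
\max_{\D^d}p=0,\qquad\max_{2\D^d}p=1,\qquad\max_{2^k\D^d}p\le2\cdot2^{k(1-\epsilon)}\quad(k\ge1).
\]
We write $\nabla_y$ for the gradient in the imaginary directions.

\begin{lemma}\label{lem:psh}
There are $T,c,C>0$ such that, for all $p\in\mathcal U$ and $0<t\le20$, the set of $u\in T\D^d$ satisfying
\[
|\nabla_yp(u)|\ge c\qquad\text{and}\qquad\max_{u+t\D^d}p\le p(u)+Ct
\]
has measure at least $c$.
\end{lemma}

\begin{proof}
We use \cite[Theorem 4.1.9]{Ho}. If a sequence of subharmonic functions is locally uniformly bounded above and does not tend to $-\infty$ locally uniformly, then a subsequence $p_k$ converges in $L^1_{\rm loc}$ to a subharmonic function $p$, and $\limsup\max_Kp_k\le\max_Kp$ for compact $K$. Thus $\mathcal U$ is relatively compact in $L^1_{\rm loc}$. The Laplacians of its members have locally bounded mass, so the Riesz representation bounds their gradients in $L^q_{\rm loc}$ for some $q>1$.

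A limit $p$ of members of $\mathcal U$ is plurisubharmonic and bounded above by a function of sublinear growth. It is nonconstant, because $p\le0$ near $0$ and $\max_{2\D^d}p\ge1$. If $\nabla_yp=0$, then $p$ is a convex function of the real variables, and sublinear growth forces it to be constant. So $\nabla_yp\ne0$. By compactness there are $T,c_0>0$ with $\int_{T\D^d}|\nabla_yp|\ge c_0$ for all $p\in\mathcal U$. H\"older's inequality then gives $c>0$ such that $|\nabla_yp|\ge c$ on a subset of $T\D^d$ of measure at least $2c$.

The sub-mean value inequality on the polydiscs $u+w+t\D^d$, for $w\in t\D^d$, gives
\[
\max_{u+t\D^d}p-p(u)\le\frac{4^d}{|2t\D^d|}\int_{2t\D^d}|p(u+w)-p(u)|\,dw .
\]
The integral of the right side over $u\in T\D^d$ is at most $C't\|\nabla p\|_{L^1((T+40)\D^d)}\le C''t$. By Chebyshev's inequality, the second condition fails on a set of measure at most $c$ once $C$ is large.
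\end{proof}

\begin{lemma}[Phase coordinate]\label{lem:phase}
Let $R$ be large and let $\mu$ be a Borel probability measure on $\R^d$. Let $Q_0\ne0$ be a polynomial of degree at most $R$ with a zero in $x+\D^d$ for every $x\in\supp\mu$. Then there are a translate $Q$ of $Q_0$ by a complex vector, a scale $\rho\in[R^{-2},5R^{-\epsilon/2}]$, and a Borel set $G\subset\supp\mu$ with $\mu(G)\ge c(\log R)^{-2}$, with the following property. For each $x\in G$ we have $Q(x)\ne0$, and for some $\lambda\in[R^\epsilon,4R^{3\epsilon}]$ the polynomial $q(w)=Q(x+\lambda\Lambda_\rho w)/Q(x)$ satisfies
\begin{equation}\label{eq:q}
\max_{\D^d}|q|\le C,\qquad|\operatorname{Im}\nabla q(0)|\ge c .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1. Growth rates.} Fix $x\in\supp\mu$. For integers $i,j\ge0$ put
\[
A_i(j)=\max_{z\in\D^d}\log|Q_0(x+2^j\Lambda_{2^{-i}}z)|,\qquad m_i(j)=A_i(j+1)-A_i(j).
\]
By the three circles theorem, $m_i(j)$ is nondecreasing in $j$, and $0\le m_i(j)\le R$.

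If $j\ge i$, then $2^j\Lambda_{2^{-i}}\D^d\supset\D^d$, so the polynomial in the definition of $A_i(j)$ has a zero $z_0\in\D^d$. Apply the Schwarz lemma on $z_0+2\D^d\subset z_0+4\D^d$. This gives $A_i(j+3)-A_i(j)\ge\log2$, and hence
\begin{equation}\label{eq:mlow}
m_i(j+2)\ge1/5\qquad(j\ge i).
\end{equation}
Since $\Lambda_{1/2}\D^d\subset\D^d\subset2\Lambda_{1/2}\D^d$, we also have $A_{i+1}(j)\le A_i(j)\le A_{i+1}(j+1)$. Therefore $m_i(j)\le2m_{i+1}(j+1)$.

\emph{Step 2. Choice of scales.} Define
\[
\omega_i=\max_{j\ge i}\,2^{-j(1-\epsilon)}m_i(j).
\]
By Step 1, $\omega_0\ge1/20$, $\omega_i\le4\omega_{i+1}$, and $\omega_i\to0$. Let $i$ be the first index with $\omega_i\le R^{-\epsilon}$, and put $\rho=2^{-i}$. For large $R$ we have $i\ge1$, so $\omega_i>R^{-\epsilon}/4$. The bound $\omega_i\ge4^{-i}/20$ gives $\rho\le5R^{-\epsilon/2}$.

Let $j\ge i$ be the least index attaining $\omega_i$. Put $\ell=2^j$ and $m=m_i(j)$. From $\omega_i\ell^{1-\epsilon}=m\le R$ we get $1/\rho\le\ell\le R^2$. Thus
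\[
\lambda:=\ell/m=\ell^\epsilon/\omega_i\in[R^\epsilon,4R^{3\epsilon}].
\]
By maximality, $m_i(j+l)\le2^{l(1-\epsilon)}m$ for all $l\ge0$. With \eqref{eq:mlow} this gives $m\ge1/20$. Summing over $l$ shows that
\[
p(z)=m^{-1}\big(\log|Q_0(x+\ell\Lambda_\rho z)|-A_i(j)\big)
\]
belongs to $\mathcal U$.

\emph{Step 3. Choice of translation.} Let $u$ belong to the set given by Lemma~\ref{lem:psh} for this $p$ and $t=1/m$. Put $Q=Q_0(\cdot+\ell\Lambda_\rho u)$. Then $Q(x)\ne0$, and
\[
\log|q(w)|=m\big(p(u+w/m)-p(u)\big).
\]
Hence $|q|\le e^C$ on $\D^d$. By the Cauchy--Riemann equations, $\operatorname{Im}\nabla q(0)=-\nabla_yp(u)$. So \eqref{eq:q} holds.

The pair $(i,j)$ is a Borel function of $x$ and takes $O((\log R)^2)$ values. Fix its most likely value under $\mu$. For each $x$ in that class, a set of $u\in T\D^d$ of measure at least $c$ works. By Fubini's theorem, a single $u$ works for a set $G$ of measure at least $c'(\log R)^{-2}$.
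\end{proof}

\subsection{Hyperplane support lemma}
We need the Remez inequality of Brudnyi--Ganzburg \cite{BG}. For a real polynomial $P$ of degree at most $n$ and a set $E\subset B(t)$ of positive measure,
\begin{equation}\label{eq:remez}
\sup_{B(t)}|P|\le\big(4d\,|B(t)|/|E|\big)^n\sup_E|P| .
\end{equation}

\begin{proposition}[Hyperplane support]\label{prop:hyper}
If there is a nonzero porous distribution on $\R^d$, then there is one supported in an affine hyperplane.
\end{proposition}

\begin{proof}
Let $f\ne0$ be porous, $X=\supp f$ and $Y=\supp\hat f$. Since $Y$ is nonempty, \eqref{eq:NO} with $V=\R^d$ shows that $X$ is porous along $\R^d$ at all scales. By Lemma~\ref{lem:sparse} there is $\gamma\in(0,1)$ such that $O(R^{d-\gamma})$ unit lattice cubes meet $X\cap B(R+1)$. Let $R\to\infty$ through the integers, and put
\[
\sigma=\frac{\gamma}{4d},\quad\epsilon=\frac\sigma{10},\quad n=\lfloor R^{1-\sigma}\rfloor,\quad L=\lfloor R^\sigma\rfloor,\quad K=R^{\epsilon/3}.
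\]
Constants below may depend on $f$, but not on $R$.

\emph{Step 1. A space of polynomial multiples.} Fix $s\in(1-\sigma,1)$. Choose $\psi$ with $\hat\psi\in C_c^\infty(B(1))$ and $|\psi(x)|\le Ce^{-2|x|^s}$; a Gevrey bump $\hat\psi$ of order less than $1/s$ will do. After translating $\psi$, we may assume $\psi f\ne0$. Let $\phi_R$ be a standard mollifier at scale $R^{-3}$, and set $f_R=\psi\cdot(f*\phi_R)$. Then $|f_R(x)|\le R^Ce^{-|x|^s}$. Let
\[
\mathcal H=\{Pf_R:\deg P\le n\}.
\]
This space has dimension $\binom{n+d}d$, and every $g\in\mathcal H$ satisfies
\begin{equation}\label{eq:supp}
\supp g\subset X+B(R^{-3}),\qquad\supp\hat g\subset Y+B(1).
\end{equation}

We claim that every unit vector $g=Pf_R$ in $\mathcal H$ has at least half of its mass in $B(R)$. Since $f_R\to\psi f\ne0$, we have $\int_{B(r_0)}|f_R|\ge c$ for some fixed $r_0$. So $|f_R|\ge c'$ on a subset of $B(r_0)$ of measure at least $R^{-C}$. On half of that subset, $|P|\le R^C$ by Chebyshev's inequality. Apply \eqref{eq:remez} to the real and imaginary parts of $P$ with $t=|x|\ge R$. This gives $|P(x)|\le|x|^{Cn}$. Since $n\le|x|^{1-\sigma}$, it follows that $|g(x)|\le e^{-|x|^s/2}$ for $|x|\ge R$, which proves the claim.

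\emph{Step 2. Choice of the polynomial.} For an orthonormal basis $(e_i)$ of $\mathcal H$, define the probability measure
\[
\mu_0=(\dim\mathcal H)^{-1}\sum_i|e_i(x)|^2\,dx .
\]
It does not depend on the basis, and $\mu_0(B(R))\ge1/2$. By linear algebra, some polynomial $Q_0\ne0$ of degree $n_0\le CR^{1-4\sigma}$ vanishes at the centers of all unit lattice cubes meeting $X\cap B(R+1)$. By \eqref{eq:supp}, Lemma~\ref{lem:phase} applies to $Q_0$ and the normalized restriction of $\mu_0$ to $B(R)$. We obtain $Q$, $\rho$ and $G\subset B(R)$ with $\mu_0(G)\ge c(\log R)^{-2}$.

\emph{Step 3. Localization to a level set.} On $\R^d$ the function $|Q|^2$ is a polynomial. Consider the subspace
\[
\mathcal H'=\{|Q|^{2L}Pf_R:\deg P\le n-2Ln_0\}\subset\mathcal H .
\]
It has almost full dimension:
\[
\frac{\dim\mathcal H'}{\dim\mathcal H}\ge1-\frac{2dLn_0}n\ge1-CR^{-2\sigma}.
\]
Compute $\mu_0(G)$ in an orthonormal basis that extends one of $\mathcal H'$. We find a unit vector $g=|Q|^{2L}Pf_R\in\mathcal H'$ with
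\[
\int_G|g|^2\ge\mu_0(G)-CR^{-2\sigma}\ge c(\log R)^{-2}.
\]
Off the zeros of $Q$, put $U=Q/\overline Q$, so that $|U|=1$. For $b\in\mathbb C$ with $|b|=1$, define
\[
g_b=\big(1-\tfrac14|U-b|^2\big)^Lg=4^{-L}\,|Q+b\overline Q|^{2L}Pf_R .
\]
The second expression shows that $g_b\in\mathcal H$, so $g_b$ satisfies \eqref{eq:supp}. The average of $(1-\frac14|U-b|^2)^{2L}$ over $b$ is at least $cL^{-1/2}$. We can therefore fix $b$ such that
\begin{equation}\label{eq:gb}
\int_G|g_b|^2\ge R^{-1},\qquad|g_b|\le e^{-L^{1/3}/4}|g|\quad\text{a.e.\ off }\Sigma,
\end{equation}
where $\Sigma=\{x:Q(x)\ne0,\ |U(x)-b|\le L^{-1/3}\}$.

\emph{Step 4. Rescaling.} Put
\[
g'(y)=(\det\Lambda_\rho)^{1/2}g_b(\Lambda_\rho y),\qquad G'=\Lambda_\rho^{-1}G,\qquad\Sigma'=\Lambda_\rho^{-1}\Sigma .
\]
Take $\kappa$ with $\hat\kappa\in C_c^\infty(B(1))$ and $\int\kappa=1$. Let $\zeta$ be the convolution of $K^{-d/2}\kappa(\cdot/\sqrt K)$ with the indicator of $\{\dist(\cdot,G')\le K/2\}$. Then $\zeta$ is uniformly bounded and $\supp\hat\zeta\subset B(K^{-1/2})$. Moreover $\zeta=1+O(R^{-\infty})$ on $G'$, and $\zeta=O(R^{-\infty})$ where $\dist(\cdot,G')\ge K$. Define
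\[
Z_R=\{y\in\Sigma'\cap\supp g':\dist(y,G')<K\}.
\]
By \eqref{eq:gb}, $\|\zeta g'\|\ge R^{-1}$ and $\|\one_{Z_R^c}\zeta g'\|=O(R^{-\infty})$. By \eqref{eq:supp} and the bounds on $\rho$,
\[
Z_R\subset\Lambda_\rho^{-1}X+B(R^{-1}),\qquad\supp\widehat{\zeta g'}\subset\Lambda_\rho Y+B(\rho^{\alpha_*}+K^{-1/2}).
\]
Both radii tend to $0$, and $(\Lambda_\rho^{-1}X,\Lambda_\rho Y)$ is admissible at all scales. Apply Lemma~\ref{lem:compact} to $\zeta g'/\|\zeta g'\|$. Along a subsequence we obtain points $x_R$ and a nonzero porous $f'$ whose support consists of limits of points of $Z_R-x_R$.

\emph{Step 5. Flatness.} Let $z\in Z_R$. Choose $y_0\in G'$ with $|z-y_0|<K$, and let $\lambda,q$ be attached to $\Lambda_\rho y_0\in G$ by Lemma~\ref{lem:phase}. For real $v$ with $|v|\le2K$, the Cauchy estimates and \eqref{eq:q} give
\[
\frac{U(\Lambda_\rho(y_0+v))}{U(\Lambda_\rho y_0)}=\frac{q(v/\lambda)}{\overline{q(v/\lambda)}}=1+\frac{2i}\lambda\operatorname{Im}\nabla q(0)\cdot v+O(K^2/\lambda^2).
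\]
Any two values of $U$ on $\Sigma$ differ by at most $2L^{-1/3}$. Let $\mathbf n_R(z)$ be the unit vector in the direction of $\operatorname{Im}\nabla q(0)$. Then every $z'\in Z_R$ with $|z'-z|\le K$ satisfies
\[
|\mathbf n_R(z)\cdot(z'-z)|\le C\big(\lambda L^{-1/3}+K^2/\lambda\big)\le C\big(R^{-\sigma/30}+R^{-\epsilon/3}\big).
\]
Fix $x_0\in\supp f'$ and choose $z_R\in Z_R$ with $z_R-x_R\to x_0$. Pass to a subsequence with $\mathbf n_R(z_R)\to\mathbf n$. Since $K\to\infty$, the last estimate gives $\mathbf n\cdot(x-x_0)=0$ for every $x\in\supp f'$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:uniq}}
We induct on $d$. Suppose there is a nonzero porous distribution on $\R^d$. By Proposition~\ref{prop:hyper} and a translation, there is one, $f$, supported in $\mathbf n^\perp$ for some unit vector $\mathbf n$.

\emph{Step 1. An invariant hyperplane.} The distribution $f^k=f\circ\Lambda_k$ is porous and supported in $(\Lambda_k\mathbf n)^\perp$. As $k\to\infty$, the vector $\Lambda_k\mathbf n/|\Lambda_k\mathbf n|$ converges to a unit vector $\mathbf n'$ lying in one block. Choose $\phi_k,\hat\psi_k\in C_c^\infty(B(1/k))$ such that $g_k=\psi_k\cdot(f^k*\phi_k)$ has $L^2$ norm $1$. The supports of $g_k$ and $\hat g_k$ lie within $1/k$ of those of $f^k$ and its Fourier transform. Apply Lemma~\ref{lem:compact} with $Z_k=\supp f^k+B(1/k)$. It yields a nonzero porous $f'$ supported in a hyperplane with normal $\mathbf n'$.

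Rotations of a block commute with $\Lambda_r$ and preserve porosity. After such a rotation, a relabeling of coordinates and a translation, we may assume $\supp f'\subset\{x_d=0\}$.

\emph{Step 2. Lowering the dimension.} Since $f'$ has finite order, there is a largest $j\ge0$ with $x_d^jf'\ne0$. Then $x_d^jf'=f''\otimes\delta_0$ for some nonzero $f''\in\mathcal S'(\R^{d-1})$. Its Fourier transform is $\widehat{f''}\otimes1$, so
\[
\supp f''\times\{0\}\subset\supp f',\qquad\supp\widehat{f''}\times\R\subset\supp\widehat{f'} .
\]
If $d=1$, this says $\supp\widehat{f'}=\R$, which contradicts \eqref{eq:NO} for $V=0$.

If $d\ge2$, let $V\subset\R^{d-1}$ be invariant, with orthogonal complement $W$ in $\R^{d-1}$. At any scale, porosity of $\supp f'$ along $V\times\{0\}$ implies porosity of $\supp f''$ along $V$. Likewise, porosity of $\supp\widehat{f'}$ along $W\times\R$ implies porosity of $\supp\widehat{f''}$ along $W$. So $f''$ is porous on $\R^{d-1}$, with the same $\nu$. This contradicts the induction hypothesis. \qed

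\appendix

\section{Porous sets are sparse}
\begin{lemma}\label{lem:sparse}
If $X$ is $\nu$-porous along $\R^d$ at every scale, there is $\gamma\in(0,1)$ such that $O(R^{d-\gamma})$ closed unit lattice cubes meet $X\cap B(R)$, for $R\ge1$.
\end{lemma}

\begin{proof}
For $j\ge0$, the \emph{boxes of generation $j$} are the closed dyadic boxes with sides $2^{\lfloor j\alpha_i\rfloor}$. These grids are nested, and generation $0$ consists of the unit cubes. Put $r=2^{j-J_0}$, with $J_0$ large and fixed. The image under $\Lambda_r^{-1}$ of a box of generation $j$ contains a ball of radius $1+1/\nu$. Hence it contains a ball of radius $\nu/2$ that misses $\Lambda_r^{-1}X$. For large fixed $J$ and $j\ge J$, the images of the boxes of generation $j-J$ have diameter less than $\nu/2$. So each box of generation $j$ has a sub-box of generation $j-J$ that misses $X$.

There are at most $2^{d(J+1)}$ such sub-boxes. Therefore, in a box of generation $kJ$, the proportion of unit cubes meeting $X$ is at most $(1-2^{-d(J+1)})^k$. Take the largest $k$ with $2^{kJ}\le R$. The boxes of generation $kJ$ that meet $B(R)$ have total volume $O(R^d)$, and the lemma follows.
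\end{proof}

\section{Coordinate subspaces in sponges}\label{app:slices}
If the $M_i$ are distinct, the invariant subspaces are the coordinate subspaces $V_I$, with $I\subset\{1,\dots,d\}$. An \emph{$I$-slice} of $\Z_\bM$ is obtained by fixing the digits $a_i=c_i$ for $i\notin I$. If $\mathcal A$ contains this slice, then $\bX$ contains the translate of $V_I$ on which $x_i=c_i/(M_i-1)$ for $i\notin I$.

Conversely, suppose $\mathcal A$ contains no $I$-slice, and fix the coordinates outside $I$. Modulo integers, they have finitely many digit expansions. For each expansion, a fixed proportion of the choices of the remaining digits is forbidden at every place. So $\bX$ meets every translate of $V_I$ in a null set.

Thus $(\mathcal A,\mathcal B)$ has an orthogonal pair exactly when, for some $I$, the alphabet $\mathcal A$ contains an $I$-slice and $\mathcal B$ contains an $I^c$-slice. For $d=2$ this is the row and column condition of \cite[Theorem 1.2]{JZZ}.

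\end{document}
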